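\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Bilipschitz embeddings of expanders into Banach spaces\\ of type 2 or cotype 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Let $1<p\le 2\le q<\infty$ and $p<q$. We
construct a Banach space $Y$ of type $p$ and cotype $q$ with the
following properties:
\begin{itemize}
\item Finite connected graphs with a bounded ratio of diameter to
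girth embed into $Y$ with uniformly bounded distortions. This
includes the Ramanujan graphs of Lubotzky, Phillips, and Sarnak.
\item Random regular graphs embed into $Y$ with distortion of order
$(\frac1p-\frac1q)^{-1}$, and no space of type $p$ and cotype $q$
gives a smaller order.
\item There is a symmetric Markov semigroup whose extension to
$L_2(Y)$ is not analytic. This disproves a conjecture of Pisier.
\end{itemize}

\noindent{\bf 2020 Mathematics Subject Classification:} Primary:
46B85; Secondary: 05C12, 05C48, 46B07, 46B70, 47D07

\section{Introduction}

One way to describe a class of Banach spaces in metric terms is to
name the metric spaces which its members cannot contain. We write
$c_X(T)$ for the infimum of distortions of embeddings of a metric
space $T$ into a Banach space $X$. Graphs are finite, simple and
unweighted, and $d_G$ is the graph distance.

\begin{definition}[\cite{Ost13a}]
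Metric spaces $\{T_\alpha\}$ are {\it test-spaces} for a class
$\mathcal P$ of Banach spaces if $\mathcal P$ consists exactly of
those $X$ for which $\sup_\alpha c_X(T_\alpha)=\infty$.
\end{definition}

We are concerned with classes defined by type and cotype. Let
$\xi_i$ be independent random signs. A space has {\it type} $p$ if
$(\E\|\sum\xi_ix_i\|^2)^{1/2}\le K(\sum\|x_i\|^p)^{1/p}$ for some $K$
and all finite sequences $(x_i)$. It has {\it cotype} $q$ if
$(\sum\|x_i\|^q)^{1/q}\le K(\E\|\sum\xi_ix_i\|^2)^{1/2}$. Type $p>1$
and cotype $q<\infty$ are called nontrivial.

Binary trees are test-spaces for superreflexivity \cite{Bou86},
Hamming cubes for nontrivial type \cite{BMW86}, and
$\ell_\infty$-grids for nontrivial cotype \cite{MN08}. Ostrovskii
\cite{Ost13a} proved that every class whose test-spaces form a
sequence of finite-dimensional normed spaces also has test-spaces
which are graphs of maximum degree $3$. His graphs are built from nets
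in the given spaces. He also suggested going in the opposite
direction, from a natural family of metric spaces to the class which
it determines. Among graphs of bounded degree the first families to
consider are expanders, and in particular random regular graphs. The
following is known about them.

\begin{itemize}
\item[{\bf (i)}] The distortion of an $N$-vertex expander in $L_s$,
$1\le s<\infty$, has the largest possible order $\log N$
\cite{LLR95,Mat97}. The same holds in every infinite-dimensional
space with an unconditional basis and nontrivial cotype \cite{Oza04};
see \cite{Pol26} for recent quantitative bounds.

\item[{\bf (ii)}] Some expanders do not embed, even coarsely, into any
space of nontrivial type. This is a theorem of V.~Lafforgue
\cite{Laf09}.

\item[{\bf (iii)}] Graphs of minimum degree at least $3$ and girth $g$
have distortion at least a constant times a power of $g$ in each
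superreflexive space \cite{LMN02,NPSS06}. The proof uses Markov type,
and by \cite{Ope26} no other Banach space has nontrivial Markov type.

\item[{\bf (iv)}] The recent preprint \cite{Uni26} gives a coarsely
and uniformly universal Banach space of nontrivial cotype. Such a
space contains expanders coarsely. It has trivial type by {\bf (ii)},
and it cannot be universal for bilipschitz embeddings by \cite{MN08}.
\end{itemize}

These results leave the following problem open.

\begin{problem}\label{P:main}
{\bf (a)} Is every sequence of expanders a family of test-spaces for
nontrivial cotype? Is this true at least for random regular graphs?

\smallskip\noindent{\bf (b)} Can a sequence of expanders embed with
uniformly bounded distortions into a space of nontrivial type?
\end{problem}

Questions of this kind, often stated for coarse embeddings or for
Poincar\'e inequalities, are discussed in \cite{Pis10}, \cite{MN14},
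\cite[Chapter 11]{Ost13b}, and \cite{Alt26}.

We show that the answer to both questions in {\bf (a)} is negative and
that the answer to {\bf (b)} is positive. A space having both type $2$
and cotype $2$ is isomorphic to a Hilbert space \cite{Kwa72}, and so
does not contain expanders. It turns out that this is the only pair of
exponents which excludes them (Theorem \ref{T:girth}). For every other
pair we find the best possible distortion of a random regular graph,
up to an absolute factor (Theorem \ref{T:random}). In Section
\ref{S:semigroup} the same spaces are used to disprove Pisier's
conjecture on the analyticity of symmetric Markov semigroups.

\section{Graphs with large girth in spaces of given type and cotype}

Throughout the paper $1<p\le2\le q<\infty$, $p<q$, and
\[\beta=\frac1p-\frac1q.\]
The letters $C$ and $c$ denote positive absolute constants which may
change from line to line. A random regular graph can have a few short
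cycles, so we use a condition which is weaker than large girth. It is
a version of a standard condition in the theory of random graphs.

\begin{definition} Let $R\in\mathbb N$. A graph is
{\it $R$-tangle-free} if each of its subgraphs having more edges than
vertices has more than $R$ edges.
\end{definition}

A graph of girth $g$ is $g$-tangle-free. Our main result places no
restriction on degrees.

\begin{theorem}\label{T:girth}
There is a separable reflexive Banach space $Y=Y_{p,q}$ of type $p$
and cotype $q$ with the following property. For each $R$ and each
connected $R$-tangle-free graph $G$, the metric space
$(V(G),\min\{d_G,\beta R\})$ embeds into $Y$ with distortion at most
$C$. In particular,
\[c_Y(G)\le C\max\Big\{1,\frac{\diam G}{\beta R}\Big\}.\]
\end{theorem}

The $d$-regular Ramanujan graphs of \cite{LPS88} have both girth and
diameter of order $\log_{d-1}N$, where $N$ is the number of vertices.
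So they are explicit expanders satisfying $c_Y(G)\le C/\beta$. The
dependence on $\beta$ in Theorem \ref{T:girth} is sharp:

\begin{theorem}\label{T:random}
Let $d\ge3$, let $G_N$ be a uniformly random $d$-regular graph on $N$
vertices, and let $X$ be any Banach space of type $p$ and cotype $q$.
With probability tending to $1$ as $N\to\infty$,
\[c_{Y_{p,q}}(G_N)\le \frac C\beta\qquad\hbox{and}\qquad
c_X(G_N)\ge \frac c\beta.\]
\end{theorem}

It also follows that such graphs can never play the role of the graphs
in \cite{Ost13a}.

\begin{corollary}\label{C:test}
Let $G_n$ be connected $R_n$-tangle-free graphs with
$\sup_n\diam G_n/R_n<\infty$. Let $\{X_m\}$ be finite-dimensional
normed spaces such that a Banach space $X$ satisfies
$\sup_nc_X(G_n)<\infty$ if and only if it contains uniformly
isomorphic copies of $\{X_m\}$. Then the spaces $X_m$ are uniformly
Euclidean. In particular, $\{G_n\}$ is not a sequence of expanders.
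\end{corollary}

\begin{proof} The spaces $X_m$ embed uniformly into $Y_{2,3}$ and into
$Y_{3/2,2}$. So their type $2$ and cotype $2$ constants are bounded,
and they are uniformly Euclidean by \cite{Kwa72}. Therefore
$\sup_nc_{\ell_2}(G_n)<\infty$, which is impossible for expanders.
\end{proof}

\begin{remark} By {\bf (i)} and {\bf (iii)}, the space $Y$ cannot have
an unconditional basis and cannot be superreflexive. By {\bf (ii)},
Theorem \ref{T:girth} does not extend to arbitrary expanders.
\end{remark}

The main step is a construction for graphs of maximum degree $3$. We
denote closed balls by $B(v,r)$. A set $Q$ of vertices is {\it
star-shaped about} $v$ if it contains $v$ and all shortest paths from
$v$ to points of $Q$. For a sequence $\chi(0),\chi(1),\dots$ with
$\chi(j)=0$ for $j\ge r$ we put
\[[\chi]=\Big(r\sum_{i=0}^{r-1}(\chi(i)-\chi(i+1))^2\Big)^{1/2}.\]

\begin{lemma}\label{L:main}
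Let $G$ be a connected $R$-tangle-free graph with vertex set $V$,
$|V|\ge2$, and maximum degree at most $3$. Suppose that
$r=\lfloor\frac\beta{16}\lfloor R/8\rfloor\rfloor\ge1$. Then there is
a normed space $Y(G,R)=(\R^V,\|\cdot\|)$ such that:
\begin{itemize}
\item[{\bf (a)}] It has type $p$ and cotype $q$ with constants
depending on $p$ and $q$ only.
\item[{\bf (b)}] $\max_{x\in V}|g(x)|\le C\|g\|$ for all $g\in\R^V$.
\item[{\bf (c)}] If $Q$ is star-shaped about $v$, at most two edges
join $Q\cap B(v,r)$ to $V\setminus Q$, and $\chi(j)=0$ for $j\ge r$,
then $\|\one_Q\,\chi(d_G(v,\cdot))\|\le C[\chi]$.
\end{itemize}
\end{lemma}

Under the assumptions of the lemma $R\ge128r$, and hence
\begin{equation}\label{E:onecycle}
\hbox{each ball of radius $r+3$ in $G$ contains at most one cycle.}
\end{equation}
Otherwise the ball would contain two edges outside a shortest-path
tree rooted at its center. These edges, together with the tree paths
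from their ends to the center, would form a subgraph with more edges
than vertices and with at most $4(r+3)+2\le R$ edges.

\begin{proof}[Proof of Theorem \ref{T:girth}, assuming Lemma \ref{L:main}]
Let $Y$ be the $\ell_2$-sum of the spaces $Y(G,R)$ over the countably
many pairs $(G,R)$ to which the lemma applies. It is separable and
reflexive. By {\bf (a)} and Minkowski's inequality it has type $p$ and
cotype $q$.

First let $(G,R)$ be one of these pairs. Put $\chi(j)=(1-j/r)_+$ and
$\psi(j)=\sum_{i\ge j}\chi(i)$, so that $[\chi]=1$ and $[\psi]\le r$.
Define $f:V\to Y(G,R)$ by $f(v)=\psi(d_G(v,\cdot))$. We claim that
\begin{equation}\label{E:embed}
c\min\{d_G(u,v),r\}\le\|f(u)-f(v)\|\le C\min\{d_G(u,v),r\}.
\end{equation}
The value of $f(u)-f(v)$ at $u$ is
$\sum_{i<d_G(u,v)}\chi(i)\ge\frac12\min\{d_G(u,v),r\}$, so the lower
bound follows from {\bf (b)}. By {\bf (c)} with $Q=V$ we have
$\|f(v)\|\le Cr$. It remains to show that $\|f(v)-f(v')\|\le C$ for
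adjacent $v,v'$.

Let $Q=\{x:d_G(x,v)<d_G(x,v')\}$, and define $Q'$ by exchanging $v$
and $v'$. Then
\[f(v)-f(v')=\one_Q\,\chi(d_G(v,\cdot))-\one_{Q'}\,\chi(d_G(v',\cdot)).\]
By the triangle inequality, $Q$ is star-shaped about $v$ and
$V\setminus Q$ is star-shaped about $v'$. So $Q\cap B(v,r)$ and
$B(v',r+2)\setminus Q$ are disjoint connected subsets of $B(v,r+3)$.
Every edge from $Q\cap B(v,r)$ to $V\setminus Q$ joins these two sets,
and by \eqref{E:onecycle} there are at most two such edges. Thus
{\bf (c)} applies to $Q$, and in the same way to $Q'$. This proves
\eqref{E:embed}.

Now let $G$ be any connected $R$-tangle-free graph with at least two
vertices. We reduce its degrees by the device of short and long paths
from \cite{Ost13a}. Let $L$ be an integer exceeding all degrees.
Replace each vertex $v$ by a short path with $\deg v$ vertices.
Replace each edge $uv$ by a long path of length $L$ joining the short
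paths of $u$ and $v$, so that each vertex of a short path is an end of
exactly one long path. The resulting graph $H$ has maximum degree at
most $3$. If $\widetilde v$ is any vertex of the short path of $v$,
chosen once for each $v$, then
\[Ld_G(u,v)\le d_H(\widetilde u,\widetilde v)\le3Ld_G(u,v).\]

The graph $H$ is $LR$-tangle-free. Indeed, let $W$ be a subgraph with
more edges than vertices. Deleting vertices of degree at most $1$
preserves this property, so we may assume that $W$ consists of $n$
entire long paths and of nonempty parts of $k$ short paths. Then
$0<|E(W)|-|V(W)|\le n-k$. The corresponding subgraph of $G$ has $n$
edges and $k$ vertices, so $n>R$ and $|E(W)|>LR$.

For large $L$ the number $r$ associated with $(H,LR)$ lies between
$\beta LR/256$ and $\beta LR/128$. By \eqref{E:embed} for $H$, the map
$v\mapsto f(\widetilde v)/L$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:random}]
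Put $\ell=\log_{d-1}N$. With probability tending to $1$, the graph
$G_N$ has the following three properties. Each ball of radius
$\lfloor\ell/5\rfloor$ contains at most one cycle \cite[Lemma
2.1]{LS10}. The diameter is $(1+o(1))\ell$ \cite{BF82}. All nontrivial
eigenvalues of the transition matrix $P$ of the simple random walk
have absolute value at most $(2\sqrt{d-1}+0.01)/d\le(d-1)^{-1/20}$
\cite{Fri08}. By the first property $G_N$ is
$\lfloor\ell/5\rfloor$-tangle-free, so the upper bound follows from
Theorem \ref{T:girth}.

For the lower bound we use the fact that each $n$-dimensional subspace
of $X$ is $Kn^\beta$-isomorphic to a Euclidean space, where $K$
depends on $X$, $p$ and $q$ only \cite{KRT80}. Let $f:V(G_N)\to X$
have mean zero and satisfy
$d_{G_N}(u,v)\le\|f(u)-f(v)\|\le Dd_{G_N}(u,v)$. Let $\|\cdot\|_2$ be
the norm of $L_2(X)$ for the uniform probability measure, and let
$t=\lceil21\beta\ell\rceil$. The values of $f$ span a space of
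dimension at most $N$, so for large $N$
\[\|P^tf\|_2\le KN^\beta(d-1)^{-t/20}\|f\|_2\le\tfrac12\|f\|_2 .\]
Hence $\|f\|_2\le2\|f-P^tf\|_2\le2tD$. On the other hand, balls of
radius $\ell/2$ have $O(\sqrt N)$ vertices, so $\|f\|_2\ge\ell/5$ for
large $N$. Thus $D\ge c/\beta$.
\end{proof}

\begin{remark} The model for Lemma \ref{L:main} is the construction of
Pisier and Xu \cite{PX87}. They obtained nonreflexive spaces of type
$2$, first found by James \cite{Jam78}, by real interpolation between
sequences of bounded variation and $\ell_\infty$. From their work we
take the interpolation scheme and the idea of proving type by cutting
the domain into pieces of small variation. An expander has no
sufficiently economical partition of this kind. We get a substitute by
discounting distant vertices exponentially, at a rate which grows with
the number of cuts, and we pay for the discount by letting the
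interpolated norms vary slowly with the interpolation parameter.
Exponential kernels whose rate is tied to the size of the set under
consideration were used on graphs of large girth, for a different
purpose, in \cite{CMM10}.
\end{remark}

\section{Separators in graphs with large girth}

In this section $\rho\ge2$ is an integer, and $G'$ is a graph on a
vertex set $V$ with maximum degree at most $3$ and with no cycles of
length $\le2\rho$. It need not be connected. We denote its distance by
$d'$. Every non-backtracking walk of length at most $\rho$ in $G'$ is
the unique shortest path between its ends. Put
\[\theta_l=4^{-(l+3)/\rho},\qquad l=0,1,2,\dots\]
For $A\subset V$ we say that $u$ is {\it $A$-visible} from $v$ if
$d'(u,v)<\rho$ and the shortest path between $u$ and $v$ has no inner
vertex in $A$. In particular, $v$ is $A$-visible from itself.

\begin{lemma}\label{L:sep}
Let $w:V\to[0,\infty)$ satisfy $\sum_uw(u)\le1$. There are sets
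$A_0\subset A_1\subset\dots\subset V$ with $|A_l|\le5\cdot2^l$ such
that, for each $l$ and each $v\notin A_l$,
\begin{equation}\label{E:sep}
\sum_{u\in A_l}\theta_l^{\,d'(u,v)}
+2^l\sum_{u\notin A_l}w(u)\,\theta_l^{\,d'(u,v)}\le256,
\end{equation}
where both sums are restricted to those $u$ which are $A_l$-visible
from $v$ and satisfy $d'(u,v)\le\rho/2$.
\end{lemma}

\begin{proof}
Put $A_{-1}=\emptyset$ and suppose that $A_{l-1}$ has been
constructed. Write $n=2^l$, $\theta=\theta_l$, and
$\tau=\theta^\rho=(8n)^{-2}$. Then $|A_{l-1}|\le3n$, so it suffices to
add at most $2n$ vertices. The function $\kappa(j)=(\theta^j-\tau)_+$
satisfies
\begin{gather}
\kappa(j-1)\ge\theta^{-1}\kappa(j),\qquad
\kappa(j+1)\ge\theta\kappa(j)-(1-\theta)\tau,\label{E:kappa1}\\
\kappa(j+j')\ge\kappa(j)\kappa(j')-\tau.\label{E:kappa2}
\end{gather}
For $A\subset V$ with $|A|\le5n$ let $\nu_A=1$ on $A$ and $\nu_A=nw$
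outside $A$. The total mass of $\nu_A$ is at most $8n=\tau^{-1/2}$.
Define
\[m_A(v)=\sum_{u\ A\text{-visible from }v}\nu_A(u)\,\kappa(d'(u,v)),
\qquad \Psi(A)=\sum_{v\in V}\nu_A(v)\,m_A(v).\]
For $j\le\rho/2$ we have $\theta^j\ge\sqrt\tau\ge8\tau$, and so
$\kappa(j)\ge\theta^j/2$. Thus it is enough to achieve $m_A(v)\le128$
for all $v\notin A$. Start with $A=A_{l-1}$. As long as this condition
fails, add to $A$ a vertex $v\notin A$ at which $m_A$ is largest among
vertices outside $A$.

Consider one such step, and put $m=m_A(v)>128$. For $u\in A$, sorting
the vertices visible from $u$ by the first edge of the path gives
$m_A(u)\le1+3m$. Therefore
\begin{equation}\label{E:Psi1}\Psi(A)\le32nm.\end{equation}

For a neighbor $b$ of $v$, let $m_b$ be the contribution to $m_A(v)$
of the vertices reached through $b$. We claim that $m_b\le(m+1)/2$. If
$b\in A$, then $m_b\le1$. If $b\notin A$, move from $v$ to $b$. The
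vertices reached through $b$ become closer by $1$, the other vertices
visible from $v$ become farther by $1$, and no path acquires an inner
vertex in $A$. By \eqref{E:kappa1} and the choice of $v$,
\[m\ge m_A(b)\ge\theta^{-1}m_b+\theta(m-m_b)-(1-\theta)\,8n\tau .\]
Since $8n\tau\le1$, this gives $m_b\le\frac\theta{1+\theta}(m+1)$,
which proves the claim.

The quantity $\Psi(A)$ is the sum of
$\nu_A(u)\nu_A(u')\kappa(d'(u,u'))$ over ordered pairs of mutually
visible vertices. When $v$ is added, all terms whose path contains $v$
are removed. New terms with $u=v$ or $u'=v$ appear, and their sum is
at most $2m+1$. The other terms do not change. Let $u,u'$ be visible
from $v$, at distances $j,j'$, and not both reached through the same
neighbor of $v$. If $j+j'<\rho$, the pair $(u,u')$ gives a removed
term equal to $\nu_A(u)\nu_A(u')\kappa(j+j')$; otherwise
$\kappa(j+j')=0$. By \eqref{E:kappa2} and the claim, the sum of the
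removed terms is at least
\[m^2-\sum_bm_b^2-(8n)^2\tau\ge\frac{m(m-1)}2-1.\]
Since $m>128$, we get
\begin{equation}\label{E:Psi2}
\Psi(A)-\Psi(A\cup\{v\})\ge m^2/4.
\end{equation}

Suppose that $2n$ steps are made, and let $\Psi_t$ be the value of
$\Psi$ after $t$ steps. These values are positive. By \eqref{E:Psi1}
and \eqref{E:Psi2}, $\Psi_t-\Psi_{t+1}\ge\Psi_t^2/(4096n^2)$, and
hence $\Psi_{t+1}^{-1}\ge\Psi_t^{-1}+(4096n^2)^{-1}$. So
$\Psi_n\le4096n$. By \eqref{E:Psi2} each of the next $n$ steps lowers
$\Psi$ by more than $4096$. Thus $\Psi_{2n}<0$, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{L:main}}

\begin{proof}
Put $\ep=\beta/16<1/16$ and $\rho=\lfloor R/8\rfloor$, so that
$r=\lfloor\ep\rho\rfloor$. Choose one edge in each cycle of $G$ of
length $\le2\rho$. Let $Z$ be the set of chosen edges, and let $G'$ be
$G$ with these edges deleted. Lemma \ref{L:sep} applies to $G'$. Also,
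\begin{equation}\label{E:oneZ}
\hbox{each ball of radius $r$ in $G$ meets at most one edge of $Z$.}
\end{equation}
Otherwise two distinct cycles of length $\le2\rho$ and a path joining
them would form a subgraph with more edges than vertices and with at
most $4\rho+2r\le R$ edges.

We obtain $Y(G,R)$ as a quotient of a space of vector-valued functions
on oriented edges.

\medskip\noindent{\bf A difference operator.}
Let $S$ be the shift on $\R^r$ given by
$S(h_0,\dots,h_{r-1})=(h_1,\dots,h_{r-1},0)$, so that $S^r=0$. For
$k\ge0$ we introduce the Hilbertian norm
\[|h|_k=\Big(\sum_{i=0}^{r-1}\theta_k^{\,r-1-2i}\,h_i^2\Big)^{1/2}.\]
Since $r\le\ep\rho$, for all $k,l\ge0$ we have
\begin{equation}\label{E:norms}
|Sh|_k\le\theta_k|h|_k,\qquad |h|_l\le2^{\ep|k-l|}|h|_k,
\end{equation}
and $|\cdot|_0$ differs from the standard Euclidean norm by a factor
of at most $2$.

Let $\mathcal E$ be the set of oriented edges of $G$. We write $e^-$
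and $e^+$ for the tail and the head of $e$, and $\bar e$ for the
reversed edge. We write $e\to e'$ if both edges belong to $G'$, the
head of $e$ is the tail of $e'$, and $e'\ne\bar e$. A {\it chain} is a
sequence $e_0\to e_1\to\dots\to e_j$ with $0\le j<r$. The heads of its
edges form the unique shortest path in $G'$ from $e_0^+$ to $e_j^+$.
So a chain is determined by $e_0$ and $e_j^+$, and
$j=d'(e_0^+,e_j^+)$.

Let $\mathcal V$ be the space of all functions $F:\mathcal E\to\R^r$.
For a function $F$ on $\mathcal E$, or on a subset of $\mathcal E$, let
$\|F\|_{m,k}$ be the $\ell_m$-norm of $(|F(e)|_k)_e$. Define
\[\partial F(e)=F(e)-\sum_{e'\to e}SF(e').\]
Since $S^r=0$, the operator $\partial$ is invertible and
$F(e)=\sum S^j\partial F(e_0)$, the sum being over all chains
$e_0\to\dots\to e_j=e$. Each $e_0$ occurs at most once, so
\begin{equation}\label{E:sup}
\|F\|_{\infty,k}\le\|\partial F\|_{1,k}.
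\end{equation}

\medskip\noindent{\bf The spaces $X_a$.}
For $k\ge0$ we define two norms on $\mathcal V$:
\begin{align*}
K_k(F)&=\min\{2^{-k}\|\partial F'\|_{1,k}+\|F''\|_{\infty,k}:\ F=F'+F''\},\\
J_k(F)&=\max\{2^{-k}\|\partial F\|_{1,k},\ \|F\|_{\infty,k}\}.
\end{align*}
For $a\in[4/3,4]$ let $X_a$ be $\mathcal V$ with the norm
\[\|F\|_{X_a}=\Big(\sum_{k\ge0}4^{k/a}K_k(F)^2\Big)^{1/2}.\]
By \eqref{E:sup} we have $K_0(F)\ge\|F\|_{\infty,0}$, and by
\eqref{E:norms} we have
$K_k(F)\le2^{-(1-\ep)k}\|\partial F\|_{1,0}$. Therefore
\begin{equation}\label{E:sandwich}
\|F\|_{\infty,0}\le\|F\|_{X_a}\le C\|\partial F\|_{1,0}.
\end{equation}

As in the classical real interpolation method, this norm is
equivalent, with absolute constants, to
\begin{equation}\label{E:J}
\inf\Big\{\Big(\sum_{k\ge0}4^{k/a}J_k(F_k)^2\Big)^{1/2}:\
F=\sum_{k\ge0}F_k\Big\}.
\end{equation}
Since our norms depend on $k$, we give the argument. By
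\eqref{E:norms},
$K_l(F_k)\le2^{\ep|k-l|}\min\{1,2^{k-l}\}J_k(F_k)$, and so
\[2^{l/a}K_l(F)\le\sum_k2^{-|k-l|/8}\,2^{k/a}J_k(F_k).\]
Young's inequality gives one of the two estimates. For the other, let
$F=F'_k+F''_k$ be a decomposition at which $K_k(F)$ is attained. Put
$F_0=F'_0$ and $F_k=F'_k-F'_{k-1}=F''_{k-1}-F''_k$ for $k\ge1$. Then
$J_0(F_0)\le K_0(F)$ and $J_k(F_k)\le K_k(F)+2K_{k-1}(F)$. Also
$F=\sum F_k$, because $\|F''_k\|_{\infty,0}\le2^{\ep k}K_k(F)\to0$.

Next we identify the dual space. Put
$(h,h')=\sum_ih_ih'_{r-1-i}$. This form on $\R^r$ is symmetric, it
satisfies $(Sh,h')=(h,Sh')$, and each norm $|\cdot|_k$ is its own dual
with respect to it. Since $e\to e'$ is equivalent to
$\bar e'\to\bar e$, the nondegenerate form
\[\langle F,F'\rangle=\sum_{e\in\mathcal E}(\partial F(e),F'(\bar e))\]
on $\mathcal V$ is also symmetric. With respect to it, the norms
$\|\partial\,\cdot\|_{1,k}$ and $\|\cdot\|_{\infty,k}$ are dual to each
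other. Hence the dual norm of $K_k$ is $2^kJ_k$. The space $X_a$ is
the diagonal of the $\ell_2$-sum of the spaces
$(\mathcal V,2^{k/a}K_k)$, so its dual norm is \eqref{E:J} with $a$
replaced by the conjugate exponent $a'$. Thus
\begin{equation}\label{E:dual}
X_a^*\ \hbox{ is $C$-isomorphic to }\ X_{a'}.
\end{equation}

\medskip\noindent{\bf Decomposition along separators.}
Let $w$ and $A_l$ be as in Lemma \ref{L:sep}, and put
$\Gamma_l=\{e\in\mathcal E:e^+\in A_l\}$. Then
$|\Gamma_l|\le15\cdot2^l$. For $y:\Gamma_l\to\R^r$ and
$F\in\mathcal V$ define
\[I_ly(e)={\sum}'S^jy(e_0),\qquad U_lF(e)={\sum}''S^j\partial F(e_0).\]
Both sums are over chains $e_0\to\dots\to e_j=e$. In the first we
require that $e_0\in\Gamma_l$ and $e_1,\dots,e_j\notin\Gamma_l$. In
the second we require that the chain be disjoint from $\Gamma_l$. We
iterate the identity $F(e)=\partial F(e)+\sum_{e'\to e}SF(e')$,
stopping whenever an edge of $\Gamma_l$ is reached, and get
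\begin{equation}\label{E:split}
F=I_l(F|_{\Gamma_l})+U_lF.
\end{equation}
The function $I_ly$ equals $y$ on $\Gamma_l$, and $\partial I_ly=0$
outside $\Gamma_l$. By \eqref{E:split} it is the only function with
these properties. Also $U_lF=0$ on $\Gamma_l$, and
$\partial U_lF=\partial F$ outside $\Gamma_l$. Since
$\Gamma_{l-1}\subset\Gamma_l$, it follows that
\begin{equation}\label{E:telescope}
U_{l-1}F-U_lF=I_l\big((U_{l-1}F)|_{\Gamma_l}\big).
\end{equation}

Lemma \ref{L:sep} and the inequality $|S^jh|_l\le\theta_l^j|h|_l$ give
\begin{equation}\label{E:I}
\|I_ly\|_{\infty,l}\le C\|y\|_{\infty,l},\qquad
\|\partial I_ly\|_{1,l}\le C\|y\|_{1,l}.
\end{equation}
For the first inequality let $e\notin\Gamma_l$. In each chain
contributing to $I_ly(e)$, the vertex $e_0^+$ belongs to $A_l$ and is
$A_l$-visible from $e^+$. Each such vertex corresponds to at most
three chains. So $\sum'\theta_l^j\le3\cdot256$ by \eqref{E:sep}. For
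the second inequality note that, for $e\in\Gamma_l$,
\[\partial I_ly(e)=y(e)-\sum S^jy(e_0),\]
where the sum is over chains $e_0\to\dots\to e_j=e$ with $j\ge1$ which
meet $\Gamma_l$ exactly in their first and last edges. Fix $e_0$ and
sum $\theta_l^j$ over all chains of this kind which start at $e_0$.
There are at most two choices of $e_1$. If $e_1\in\Gamma_l$, the
contribution is at most $1$. Otherwise it is at most $256$, by
\eqref{E:sep} with $v=e_1^+$. This proves \eqref{E:I}.

We deduce that, for all $j,l\ge0$,
\begin{equation}\label{E:KI}
2^{j/a}K_j(I_ly)\le C\,2^{-|j-l|/16}\,2^{l/a-l/8}\,\|y\|_{8,l}.
\end{equation}
If $j\ge l$, then by \eqref{E:norms}, \eqref{E:I}, and H\"older's
inequality,
\[K_j(I_ly)\le C2^{\ep(j-l)}2^{-j}\|y\|_{1,l}
\le C2^{\ep(j-l)}2^{-j+7l/8}\|y\|_{8,l}.\]
If $j<l$, write $y=y'+y''$, where $y'$ consists of the $2^j$ values of
$y$ which are largest in $|\cdot|_l$ (all values, if there are fewer).
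Then $2^{-j}\|y'\|_{1,l}$ and $\|y''\|_{\infty,l}$ are both at most
$2^{-j/8}\|y\|_{8,l}$, and so
\[K_j(I_ly)\le C2^{\ep(l-j)}2^{-j/8}\|y\|_{8,l}.\]
Since $1-\frac1a-\ep$ and $\frac1a-\frac18-\ep$ are at least
$\frac1{16}$, in both cases we get \eqref{E:KI}.

\medskip\noindent{\bf The type of $X_a$.}
Let $1<s\le2$ and $\frac1s-\frac1a\ge2\ep$. We show that $X_a$ has
type $s$ with a constant depending on $\ep$ only. Such constants are
denoted by $C_\ep$.

First we fix $k$. Let $F_1,\dots,F_n\in\mathcal V$,
$b_i=J_k(F_i)$, and $\Sigma=\sum_i\xi_iF_i$. We claim that for every
$j\ge0$
\begin{equation}\label{E:onelevel}
2^{j/a}\big(\E K_j(\Sigma)^2\big)^{1/2}
\le C_\ep\,2^{-\ep|j-k|/2}\,2^{k/a}\Big(\sum_ib_i^s\Big)^{1/s}.
\end{equation}
We may assume that all $b_i>0$ and $\sum b_i^s=1$. The weight
\[w(u)=2^{-k}\sum_ib_i^{s-1}\sum_{e:\,e^+=u}|\partial F_i(e)|_k\]
has total mass at most $1$. We use the sets $A_l$ and the operators
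$I_l$, $U_l$ which correspond to this weight. They do not depend on
the signs $\xi_i$.

Let $l\ge k$ and $e\in\mathcal E$. By \eqref{E:split}, \eqref{E:I},
and \eqref{E:norms},
\[|U_lF_i(e)|_l\le C2^{\ep(l-k)}b_i.\]
By the definition of $U_l$, \eqref{E:norms}, and the bound for the
second sum in \eqref{E:sep},
\[\sum_ib_i^{s-1}|U_lF_i(e)|_l
\le2^{\ep(l-k)}{\sum}''\theta_l^{\,d'(e_0^+,e^+)}\sum_ib_i^{s-1}|\partial F_i(e_0)|_k
\le C2^{\ep(l-k)}2^{k-l}.\]
Together these inequalities give
$\sum_i|U_lF_i(e)|_l^s\le C2^{s\ep(l-k)}2^{k-l}$. The norm
$|\cdot|_l$ is Hilbertian and $s\le2$, so the Khintchine--Kahane
inequality implies
\[\big(\E|U_l\Sigma(e)|_l^8\big)^{1/8}\le C2^{-(l-k)(1/s-\ep)}.\]
In the same way $|F_i(e)|_k\le b_i$ implies
$(\E|\Sigma(e)|_k^8)^{1/8}\le C$.

Put $y_k=\Sigma|_{\Gamma_k}$ and $y_l=(U_{l-1}\Sigma)|_{\Gamma_l}$ for
$l>k$. Since $|\Gamma_l|\le15\cdot2^l$, we obtain
\begin{equation}\label{E:y}
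\big(\E\|y_l\|_{8,l}^2\big)^{1/2}\le C\,2^{l/8}\,2^{-(l-k)(1/s-\ep)},
\qquad l\ge k.
\end{equation}
The term $u=v$ in \eqref{E:sep} shows that $A_l$ contains the support
of $w$ for all large $l$. For such $l$ each $\partial F_i$ vanishes
outside $\Gamma_l$, and so $U_l\Sigma=0$. By \eqref{E:split} and
\eqref{E:telescope}, $\Sigma=\sum_{l\ge k}I_ly_l$, with finitely many
nonzero terms. By \eqref{E:KI} and \eqref{E:y}, the left-hand side of
\eqref{E:onelevel} is at most
\[C2^{k/a}\sum_{l\ge k}2^{-|j-l|/16}\,2^{-(l-k)(1/s-1/a-\ep)}
\le C2^{k/a}\sum_{l\ge k}2^{-\ep|j-l|}\,2^{-\ep(l-k)}.\]
This proves \eqref{E:onelevel}.

Now let $F_1,\dots,F_n\in X_a$. Using \eqref{E:J}, write
$F_i=\sum_kF_{i,k}$ with
$\sum_k4^{k/a}J_k(F_{i,k})^2\le C\|F_i\|_{X_a}^2$. Put
$t_k=2^{k/a}(\sum_iJ_k(F_{i,k})^s)^{1/s}$. By \eqref{E:onelevel},
\[2^{j/a}\Big(\E K_j\Big(\sum_i\xi_iF_i\Big)^2\Big)^{1/2}
\le C_\ep\sum_k2^{-\ep|j-k|/2}\,t_k.\]
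We apply Young's inequality, and then Minkowski's inequality (recall
that $s\le2$), and get the desired estimate
\[\Big(\E\Big\|\sum_i\xi_iF_i\Big\|_{X_a}^2\Big)^{1/2}
\le C_\ep\Big(\sum_kt_k^2\Big)^{1/2}
\le C_\ep\Big(\sum_i\|F_i\|_{X_a}^s\Big)^{1/s}.\]

\medskip\noindent{\bf The quotient.}
Define $a$ by $\frac1a=\frac12(\frac1p+\frac1q)$. Then
$a\in(4/3,4)$ and
\[\frac1p-\frac1a=\frac1{q'}-\frac1{a'}=\frac\beta2\ge2\ep.\]
So $X_a$ has type $p$ and, by \eqref{E:dual}, $X_a^*$ has type $q'$,
with constants depending on $\beta$ only. Define a surjection
$\Phi:\mathcal V\to\R^V$ by
\[\Phi F(x)=\frac1{\sqrt r}\sum_{e:\,e^+=x}\ \sum_{i=0}^{r-1}F(e)_i,\]
and let $Y(G,R)$ be $\R^V$ with the norm
$\|g\|=\min\{\|F\|_{X_a}:\Phi F=g\}$. As a quotient of $X_a$, it has
type $p$. Its dual is a subspace of $X_a^*$ and has type $q'$, so
$Y(G,R)$ has cotype $q$. This proves {\bf (a)}. Since
$|\Phi F(x)|\le6\|F\|_{\infty,0}$, part {\bf (b)} follows from
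\eqref{E:sandwich}.

Let $v$, $Q$, and $\chi$ be as in {\bf (c)}. Define $h\in\R^r$ by
$h_i=\sqrt r\,(\chi(i)-\chi(i+1))$. Then $|h|_0\le2[\chi]$ and
$r^{-1/2}\sum_i(S^jh)_i=\chi(j)$ for all $j\ge0$. Put
$Q_r=Q\cap B(v,r)$. For each $x\in Q_r\setminus\{v\}$ choose an
oriented edge $e_x$ with head $x$ whose tail is closer to $v$ than $x$
is. Since $Q$ is star-shaped, these edges form a spanning tree $T$ of
$Q_r$. Let $e_v$ be any oriented edge with head $v$. Put
\[F(e_x)=S^{d_G(v,x)}h\quad(x\in Q_r),\]
and let $F=0$ on the other oriented edges. Then
$\Phi F=\one_Q\,\chi(d_G(v,\cdot))$, and
$|\partial F(e)|_0\le2|h|_0$ for every $e$. By \eqref{E:sandwich} it
remains to show that $\partial F(e)\ne0$ for at most $C$ edges $e$.

Let $x=e^-$ and $y=e^+$. We discard the at most six oriented edges
incident with $v$. If $x\notin Q_r$, or if $d_G(v,x)=r$, both terms in
the definition of $\partial F(e)$ vanish. So let $x\in Q_r$ and
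$d_G(v,x)<r$. We also discard the edges $e$ of the following three
kinds:
\begin{itemize}
\item One of $e$ and $e_x$ is an orientation of an edge of $Z$.
\item $y\notin Q$.
\item $y\in Q_r$ and $xy$ is not an edge of $T$.
\end{itemize}
There are at most $C$ edges of each kind, by \eqref{E:oneZ}, by the
assumption on $Q$, and by \eqref{E:onecycle}, respectively. Each
remaining edge is either $e_y$ or $\bar e_x$. If $e=e_y$, then
$e_x\to e$ and $F(e)=SF(e_x)$. If $e=\bar e_x$, then $F(e)=0$ and the
relation $e_x\to e$ fails. In both cases $\partial F(e)=0$. This
proves {\bf (c)}.
\end{proof}

\section{Symmetric Markov semigroups with non-analytic extensions}
\label{S:semigroup}

A {\it symmetric Markov semigroup} on a probability space $\Omega$ is
a strongly continuous semigroup $(T_t)_{t\ge0}$ of self-adjoint,
positivity preserving operators on $L_2(\Omega)$ with $T_t1=1$. For
each Banach space $X$ and each $1\le s<\infty$ it extends to a
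semigroup of contractions on $L_s(\Omega;X)$, which we also denote by
$T_t$. Pisier \cite{Pis82} proved that for $1<s<\infty$ the
(complexified) extension is analytic in two cases: when $X$ is
superreflexive, and when $X$ has nontrivial type and $(T_t)$ is a
convolution semigroup on an abelian group. The second case is the
basis of his theorem that spaces of nontrivial type are $K$-convex. He
conjectured that nontrivial type suffices for every symmetric Markov
semigroup; see \cite{Arh15} for a discussion and partial results.

\begin{theorem}\label{T:semigroup}
Let $Y=Y_{p,q}$. There is a symmetric Markov semigroup on a countable
probability space $\Omega$ whose extension to $L_s(\Omega;Y)$ is not
analytic for any $s\in[1,\infty)$.
\end{theorem}

\begin{proof}
An analytic semigroup satisfies
$\sup_{0<t\le2}t\|\frac d{dt}T_t\|<\infty$. Hence, for some $B$,
\begin{equation}\label{E:analytic}
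\|T_t-T_{(1+\eta)t}\|\le B\eta\qquad(0<t\le1,\ 0<\eta\le1).
\end{equation}

Let $G_n$, $n\ge1$, be connected $3$-regular graphs with girths
$g_n\to\infty$, all large enough for Lemma \ref{L:main} to apply to
$(G_n,g_n)$. Let $r_n$ be the corresponding values of $r$. Then
$r_n\to\infty$ and $g_n\ge128r_n$. Let $P_n$ be the transition matrix
of the simple random walk on $G_n$. Let $\Omega$ be the disjoint union
of the sets $V(G_n)$, where $V(G_n)$ carries the uniform measure of
total mass $2^{-n}$. Define $T_t$ to be $\exp(tnr_n(P_n-I))$ on
$V(G_n)$. This is a symmetric Markov semigroup.

Fix $\eta\in(0,1]$. Let $\chi_n(j)$ be $1$ for $j\le(4+\eta)r_n/8$,
$0$ for $j\ge(4+3\eta)r_n/8$, and affine in between. Then
$[\chi_n]^2\le4/\eta$. For $v\in V(G_n)$ put
\[f_n(v)=\chi_n(d_{G_n}(v,\cdot))\in Y(G_n,g_n)\subset Y,\]
and let $f_n=0$ on the rest of $\Omega$. By Lemma \ref{L:main}{\bf (c)},
$\|f_n(v)\|\le C\eta^{-1/2}$.

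For $v\in V(G_n)$, the vector $T_tf_n(v)$ is a function on $V(G_n)$.
Its value at $v$ is $\E\chi_n(d_{G_n}(v,W))$, where $W$ is the
position at time $tnr_n$ of the continuous-time random walk of rate
$1$ started at $v$. Put $t_n=3/(2n)$. The values $t=t_n$ and
$t=(1+\eta)t_n$ correspond to the times $3r_n/2$ and
$3(1+\eta)r_n/2\le3r_n$. With probability tending to $1$ the walk
makes at most $4r_n<g_n/2$ jumps up to time $3r_n$. On this event its
distance from $v$ is the same as for its lift to the $3$-regular tree,
where the walk escapes with speed $1/3$. By the law of large numbers,
$d_{G_n}(v,W)/r_n$ tends in probability to $1/2$ for $t=t_n$, and to
$(1+\eta)/2$ for $t=(1+\eta)t_n$. Therefore the value at $v$ of
$(T_{t_n}-T_{(1+\eta)t_n})f_n(v)$ tends to $1$, uniformly in $v$. By
Lemma \ref{L:main}{\bf (b)},
\[\liminf_{n\to\infty}\|T_{t_n}-T_{(1+\eta)t_n}\|_{L_s(\Omega;Y)\to
L_s(\Omega;Y)}\ge c\sqrt\eta.\]
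For small $\eta$ this contradicts \eqref{E:analytic}.
\end{proof}

\end{document}
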